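\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{titlesec}
\usepackage{hyperref}

\titleformat{\section}{\normalfont\scshape\centering\Large}{\thesection}{1em}{}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection}{0.5em}{}[.]

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fU}{\mathfrak U}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}
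\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\id}{id}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\title{A monodromy criterion for good and semiabelian reduction\\ over regular bases of any characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The criterion of N\'eron--Ogg--Shafarevich and Grothendieck's criterion for semiabelian reduction both fail over regular bases of dimension greater than $1$, in positive and in mixed characteristic. We prove that they hold over every regular base once a complementary factor is allowed. An abelian variety over the fraction field of a strictly henselian regular local ring has trivial $l$-adic monodromy if and only if it embeds in the generic fibre of an abelian scheme. It has unipotent monodromy if and only if it is an isogeny factor of the generic fibre of a semiabelian scheme. We prove a similar result for $p$-divisible groups, with no bound on ramification. Examples show that neither the complementary factor nor the regularity of the base can be dropped.
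\end{abstract}

\tableofcontents

\section*{Introduction}

\subsection*{The problem of extending abelian schemes}
Let $A$ be an abelian variety over the function field of a regular scheme $S$. The criteria of \cite{Hol,Ore,HMOP} for the existence of a N\'eron model when $\dim S>1$ all start from a semiabelian scheme over $S$ with generic fibre $A$. Given such a scheme, Orecchia \cite{Ore} shows in characteristic zero that a condition on the Galois action on the Tate modules produces a N\'eron model. The subject of this article is the question that comes first: does the monodromy of $A$ tell us whether there is an abelian or semiabelian scheme to start from?

For $\dim S=1$ it does. The reduction is good when inertia acts trivially on the $l$-adic Tate module \cite{ST}, and semiabelian when inertia acts unipotently \cite[IX, 3.5]{SGA7}. For $\Q$-schemes, the first statement holds in every dimension \cite[4.2]{Gro}, and so does the second when the boundary is a normal crossing divisor \cite[V.6.7]{FC}.

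Both statements fail in the presence of a positive residue characteristic $p$. There are abelian schemes on the punctured spectrum of a two-dimensional regular local ring that do not extend over the closed point. In characteristic $p$ this goes back to \cite[4.6]{Gro}. In mixed characteristic the example is due to Raynaud, Ogus and Gabber \cite[\S 6]{dJO}, and it shows that the extension theorems of \cite[V.6]{FC} are false in the generality stated there.

The positive results obtained since then need extra hypotheses. Vasiu and Zink \cite{VZ}, and Gabber and Vasiu \cite{GV}, prove extension theorems for abelian schemes and $p$-divisible groups over regular rings of mixed characteristic and small ramification. Such a restriction is unavoidable: extension fails for $k[[x,y]]$, and for $\cO_L[[t]]$ as soon as the $p$-adic field $L$ has ramification index at least $p$. Krishnamoorthy and P\'al \cite{KP} prove, over a normal base, that an abelian scheme extends across a closed subset of characteristic $p$ if its $p$-divisible group is known to extend. One can also alter the base \cite{DelG}.

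\subsection*{Results}
We keep the base fixed, and assume only that it is regular. Let $R$ be a strictly henselian regular local ring, of any dimension and characteristic. Let $K$ be its fraction field, $G_K=\Gal(K^s|K)$, and $l$ a prime invertible in $R$. Let $A$ be an abelian variety over $K$.

\begin{theorem}[\ref{thm:good}]\label{intro:good}
The following are equivalent:
\begin{itemize}
\item[a)] $G_K$ acts trivially on $T_lA$;
\item[b)] $A$ has good reduction at every prime of height one of $R$;
\item[c)] $A$ is an abelian subvariety of the generic fibre of an abelian scheme over $R$;
\item[d)] $A$ is an isogeny factor of the generic fibre of the jacobian of a smooth proper curve over $R$.
\end{itemize}
\end{theorem}

\begin{theorem}[\ref{thm:semi}]\label{intro:semi}
The group $G_K$ acts unipotently on $T_lA$ if and only if $A$ is an isogeny factor of an abelian variety that extends to a semiabelian scheme over $R$.
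\end{theorem}

Thus every counterexample to the classical criteria over a regular base is locally a factor of an abelian variety that does extend. Theorem \ref{intro:semi} makes no assumption on the locus of bad reduction. When that locus is a normal crossing divisor, it gives a form of the extension theorem of Faltings and Chai that is valid for all regular schemes.

\begin{corollary}[\ref{cor:nc}]
Let $D$ be a normal crossing divisor on a regular scheme $S$. Let $A$ be an abelian scheme over $S\setminus D$ with semiabelian reduction at the generic points of $D$. Then, \'etale-locally on $S$, $A$ is an isogeny factor of an abelian scheme over $S\setminus D$ that extends to a semiabelian scheme over $S$.
\end{corollary}

Another consequence is that an abelian variety as in Theorem \ref{intro:good} is the generic fibre of a proper group scheme, not necessarily flat, with the N\'eron mapping property (Corollary \ref{cor:neron}).

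In mixed characteristic, these results rest on a theorem about $p$-divisible groups.

\begin{theorem}[\ref{thm:mixed}]\label{intro:pdiv}
Let $R$ be a complete regular local ring of mixed characteristic $(0,p)$ with algebraically closed residue field. Let $H$ be a $p$-divisible group over $K$ that extends over $R_\p$ for every prime $\p$ of height one. Then there are a $p$-divisible group $G$ over $R$, a closed immersion $H\to G_K$ and a homomorphism $G_K\to H$ whose composite is a power of $p$.
\end{theorem}

Under the ramification hypothesis of \cite[Theorem 1]{GV} one can take $G_K=H$; see also \cite{LM} for the related question about crystalline representations. In general the complementary factor is needed, even up to isogeny (Example \ref{ex:factor}). Regularity is needed too: unlike Grothendieck's theorem in characteristic zero, Theorem \ref{intro:good} fails for normal arithmetic surfaces (Example \ref{ex:normal}). Our results are local for the \'etale topology, and we do not know whether they hold Zariski-locally.

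\subsection*{On the proofs}
Over a complete regular local ring with perfect residue field, $p$-divisible groups are classified by free Breuil--Kisin modules \cite{Lau,ALB,Ito}. To a $p$-divisible group defined only in codimension one we attach a Breuil--Kisin module that need not be free. The central point is Theorem \ref{thm:summand}: every such module is a direct summand of a free one, up to isogeny. We write the module as a quotient of one free module and as a submodule of another, and then construct an extension of the second by the first in which it splits off. Serre--Tate theory leads from there to abelian schemes, and Mumford's construction to semiabelian schemes.

Several auxiliary steps adapt known arguments. Measuring the failure of extension by cokernels of maps between torsion Breuil--Kisin modules is the method of \cite{VZ}. We bound these cokernels by the standard argument that ideals in regular rings are tightly closed. Lemma \ref{lem:proj} extends \cite[4.3]{BMS} and a result of \cite{DLMS}. Presentations by free modules, as in Lemma \ref{lem:cover}, are used for torsion modules in \cite{Kis,VZ}. The use of purity for $F$-isocrystals in such questions is found in \cite{KP}. Finally, Proposition \ref{prop:ST} refines the fact, recalled in the introduction of \cite{GV}, that a $p$-divisible group over a complete local ring with algebraically closed residue field is a summand of that of an abelian scheme.

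\subsection*{Outline}
Section \ref{sec:gen} collects standard facts and reduces the problem to bases of finite type over $\Z$. Section \ref{sec:BK} contains the commutative algebra, which we apply to $p$-divisible groups in Section \ref{sec:pdiv}. Theorem \ref{intro:good} is proved in Section \ref{sec:good} and Theorem \ref{intro:semi} in Section \ref{sec:semi}. Section \ref{sec:ex} contains the two examples.

\section{Generalities on monodromy}\label{sec:gen}

\subsection{Conventions and standard facts}
Unless stated otherwise, $R$ is a strictly henselian regular local ring with maximal ideal $\m$, residue field $k$ and fraction field $K$, and $l$ is a prime invertible in $R$. An abelian variety $A/K$ has \emph{trivial}, resp.\ \emph{unipotent}, \emph{monodromy} if every element of $G_K$ acts trivially, resp.\ unipotently, on $V_lA=T_lA\otimes\Q_l$. We call $A$ an \emph{isogeny factor} of $A'$ if there are homomorphisms $A\to A'\to A$ whose composite is multiplication by a nonzero integer. We use the same words for abelian schemes.

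We will use the following facts.
\begin{itemize}
\item[(F1)] A continuous representation of $G_K$ that is unramified at the primes of height one of $R[1/f]$ is a local system on $\Spec R[1/f]$ (purity of the branch locus, \cite[X.3]{SGA1}). For $f=1$ it is trivial.
\item[(F2)] Over a normal noetherian domain, a homomorphism between the generic fibres of two semiabelian schemes extends uniquely \cite[I.2.7]{FC}. In particular, polarizations of abelian schemes extend.
\item[(F3)] A rational section of an abelian scheme over a regular scheme is defined everywhere \cite[8.4/6]{BLR}.
\item[(F4)] If $R$ is excellent, every finitely generated $R$-algebra that maps to the completion $\widehat R$ also maps to $R$ (Artin approximation). So data of finite presentation that exist over $\widehat R$ also exist over $R$.
\end{itemize}

\begin{lemma}\label{lem:hom}
If $A$ and $A'$ have unipotent monodromy, then $\Hom(A,A')=\Hom(A_L,A'_L)$ for every field extension $L$ of $K$.
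\end{lemma}
\begin{proof}
Every homomorphism over an algebraic closure of $L$ is defined over $K^s$. The group $G_K$ acts on $\Hom(A_{K^s},A'_{K^s})\subset\Hom(V_lA,V_lA')$ unipotently and through a finite quotient, hence trivially.
\end{proof}

\subsection{Reduction to bases of finite type}
A theorem of Popescu \cite{Pop} says that every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\Z$.

\begin{lemma}\label{lem:limit}
Let $f\in R$ be nonzero and let $A$ be an abelian scheme over $R[1/f]$ with trivial, resp.\ unipotent, monodromy. Then there exist:
\begin{itemize}
\item a strict henselization $R_1$ of a regular scheme of finite type over $\Z$, whose fraction field has the same characteristic as $K$;
\item a local homomorphism $R_1\to R$ and an element of $R_1$, also written $f$, mapping to $f$;
\item an abelian scheme over $R_1[1/f]$ with trivial, resp.\ unipotent, monodromy, whose pullback is $A$.
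\end{itemize}
\end{lemma}
\begin{proof}
Localizing and strictly henselizing the rings in Popescu's theorem, we write $R$ as a filtered colimit of rings $R_i$ of the required kind, with local transition maps. Write $f$ as a unit times a product of powers of pairwise non-associate irreducible elements $g_1,\dots,g_n$. For large $i$, both this factorization and $A$ descend to $R_i$. The $g_j$ are irreducible and pairwise non-associate in $R_i$, because $R_i\to R$ is local.

Let $\Gamma\subset\Gamma_i$ be the images in $\Aut(T_lA)$ of the fundamental groups of $R[1/f]$ and $R_i[1/f]$. The unipotent group $\Gamma$ is pro-$l$. The Galois cover that trivializes $A[l]$ descends to some $R_i[1/f]$, so $\Gamma_i$ is pro-$l$ for large $i$.

The rings $R_i$ and $R$ are factorial and their units are $l$-th powers. By Kummer theory, $g_1,\dots,g_n$ is a basis of both $H^1(R_i[1/f],\mu_l)$ and $H^1(R[1/f],\mu_l)$. Hence no nontrivial character $\Gamma_i\to\Z/l\Z$ vanishes on $\Gamma$. As $\Gamma_i$ is pro-$l$, this gives $\Gamma_i=\Gamma$.
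\end{proof}

\section{Breuil--Kisin modules that need not be free}\label{sec:BK}

Let $k$ be an algebraically closed field of characteristic $p$ and $W=W(k)$. Put
\[
\fS=W[[x_1,\dots,x_d]],\qquad J=(x_1,\dots,x_d).
\]
Let $\phi$ be the endomorphism of $\fS$ that is the Frobenius on $W$ and sends $x_i$ to $x_i^p$. It is finite and free, a basis being given by the monomials with all exponents less than $p$. We fix $E\in\fS$ with constant term $p$; the case $E=p$ is allowed. The ring $\fS/E$ is regular.

\begin{definition}
A \emph{Breuil--Kisin module} is a finitely generated torsion-free $\fS$-module $M$ with a linear map $\Phi\colon\phi^*M\to M$ whose cokernel is killed by $E$. It is \emph{free} if it is free over $\fS$.
\end{definition}

Since $\phi^*M$ is torsion-free of the same rank as $M$, the map $\Phi$ is injective. So there is a unique $\Psi\colon M\to\phi^*M$ with $\Phi\Psi=E$ and $\Psi\Phi=E$. Morphisms are linear maps commuting with $\Phi$; they also commute with $\Psi$. The dual $M^\vee=\Hom(M,\fS)$ is a Breuil--Kisin module with structure map $\Psi^\vee$.

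\subsection{Projectivity away from $p$}

\begin{lemma}\label{lem:proj}
If $M$ is a Breuil--Kisin module, then $M[1/p]$ is projective over $\fS[1/p]$.
\end{lemma}
\begin{proof}
Let $I$ be the first nonzero Fitting ideal of $M$. Its zero locus $Z$ in $\Spec\fS[1/p]$ is the set of points where $M$ is not free. We write $\phi$ also for the induced finite flat surjection of $\Spec\fS[1/p]$ onto itself; it preserves the codimension of points. The ideals $I$ and $\phi(I)\fS$ agree after inverting $E$. Hence
\begin{equation}\label{eq:Z}
Z\setminus V(E)=\phi^{-1}(Z)\setminus V(E).
\end{equation}
We make two observations.

First, the origin $V(J)$ is not in $Z$. Indeed, $E$ is a unit of $W[1/p][[x_1,\dots,x_d]]$, so $I$ and $\phi(I)$ generate the same ideal there. As $\phi$ multiplies the order of vanishing by $p$, this is the unit ideal.

Second, the sets $V_n=\phi^{-n}(V(E))$ for $n\geq0$ are pairwise disjoint. Indeed, for $n\geq1$ we have $\phi^n(E)=E^{p^n}+pw$ with $w\in\fS$, and $w$ is a unit by comparison of constant terms. So $V_0\cap V_n=\emptyset$, and the general case follows by pulling back.

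Suppose that $Z\neq\emptyset$, and let $\Sigma$ be the finite set of its points of minimal codimension. If some $z\in\Sigma$ lies in $V_0$, then \eqref{eq:Z} and induction give $\phi^{-n}(z)\subset\Sigma\cap V_n$ for all $n$. This is impossible because $\Sigma$ is finite. So $\Sigma$ does not meet $V_0$, and \eqref{eq:Z} shows that $\phi$ maps $\Sigma$ into itself. Some point of $\Sigma$ is therefore periodic. It is a prime $\p\supset I$ of $\fS$ with $p\notin\p$ and $\phi^m(\p)\subset\p$ for some $m\geq1$.

By the first observation, $\p$ contains an element $g$ whose constant term is a unit times $p^a$. Since $\phi^{mn}(g)\in\p$, we get $p^a\in\p+J^{p^{mn}}$ for all $n$. Krull's intersection theorem gives $p^a\in\p$, a contradiction.
\end{proof}

\subsection{The splitting theorem}

\begin{lemma}\label{lem:cover}
Every Breuil--Kisin module $M$ is a quotient of a free one.
\end{lemma}
\begin{proof}
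Choose a surjection $\pi\colon F\to M$ from a finite free module, and put $F'=\phi^*F$. Lift $\Phi$ and $\Psi$ to linear maps $a\colon F'\to F$ and $b\colon F\to F'$. Let $P=F\oplus F'$. Choose any isomorphism $\phi^*F'\cong F$, so that $\phi^*P=F'\oplus F$, and set
\[
\Phi_P=\begin{pmatrix}a&E-ab\\1&-b\end{pmatrix},\qquad
\Psi_P=\begin{pmatrix}b&E-ba\\1&-a\end{pmatrix}.
\]
Then $\Phi_P\Psi_P=E$, so $P$ is a free Breuil--Kisin module. Since $\pi\circ(E-ab)=0$, the surjection $(\pi,0)\colon P\to M$ is a morphism.
\end{proof}

\begin{theorem}\label{thm:summand}
For every Breuil--Kisin module $M$ there are a free Breuil--Kisin module $Q$ and morphisms $i\colon M\to Q$ and $r\colon Q\to M$ such that $r$ is surjective and $ri$ is a power of $p$.
\end{theorem}
\begin{proof}
\textbf{Step 1: two free modules.} By Lemma \ref{lem:cover} there is a surjective morphism $q\colon P\to M$ with $P$ free. Applying the lemma to $M^\vee$ and dualizing, we get a morphism $j\colon M\to P'$ with $P'$ free. By Lemma \ref{lem:proj}, $j[1/p]$ is a split injection of modules.

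\textbf{Step 2: a linear section.} In this step we invert $p$ throughout. We claim that $q$ has a linear section $s$ with $s(\im\Phi)\subset\im\Phi_P$. Such sections can be patched with a partition of unity, so we may work over the local ring of $\fS[1/p]$ at a maximal ideal. There $M$ is free.

If $E$ is a unit, any section will do. Otherwise $\coker\Phi$ is a module over the regular local ring obtained by dividing by $E$. It has projective dimension at most $1$ over the local ring of $\fS$, so it is free over that quotient by the Auslander--Buchsbaum formula. Hence $M$ has a basis $e_1,\dots,e_n$ such that $\im\Phi$ is generated by $e_1,\dots,e_m,Ee_{m+1},\dots,Ee_n$. As $q$ maps $\im\Phi_P$ onto $\im\Phi$, we can lift $e_1,\dots,e_m$ to $\im\Phi_P$. Lifting the other basis vectors arbitrarily proves the claim.

Define $s'\colon\phi^*M\to\phi^*P$ by $\Phi_Ps'=s\Phi$. Then $\Phi\circ\phi^*q\circ s'=\Phi$, so $s'$ is a section of $\phi^*q$. So is $\phi^*s$, and the difference takes values in $\ker\phi^*q$. Since $\phi^*j$ is a split injection, there is a linear map $\delta\colon\phi^*P'\to\ker\phi^*q$ with $s'-\phi^*s=\delta\circ\phi^*j$.

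\textbf{Step 3: the extension.} After multiplication by a suitable $p^a$, the maps $s$, $s'$ and $\delta$ are defined over $\fS$. They satisfy
\[
qs=p^a,\qquad \Phi_Ps'=s\Phi,\qquad s'=\phi^*s+\delta\circ\phi^*j,\qquad \phi^*q\circ\delta=0.
\]
Let $Q=P\oplus P'$, with structure map
\[
\Phi_Q=\begin{pmatrix}\Phi_P&0\\0&\Phi_{P'}\end{pmatrix}\begin{pmatrix}1&\delta\\0&1\end{pmatrix}.
\]
The second matrix is an automorphism of $\phi^*Q$, so $E$ kills $\coker\Phi_Q$. Put $i=(s,j)$ and $r=(q,0)$. Then
\[
\Phi_Q\circ\phi^*i=(\Phi_Ps',\ \Phi_{P'}\circ\phi^*j)=i\Phi,
\]
and for $(y,y')\in\phi^*Q$ we have
\[
r\Phi_Q(y,y')=\Phi\bigl(\phi^*q(y+\delta y')\bigr)=\Phi\bigl(\phi^*q(y)\bigr).
\]
So $i$ and $r$ are morphisms. Clearly $r$ is surjective and $ri=p^a$.
\end{proof}

\subsection{Gluing from codimension one}
In this subsection $E\notin p\fS$. Let $\cO$ be the $p$-adic completion of $\fS[1/E]$. An \emph{\'etale $\phi$-module} is a finite projective $\cO$-module $D$ with an isomorphism $\Phi\colon\phi^*D\to D$. For each of the finitely many minimal primes $\q$ of $(p,E)$, let $\widehat\fS_\q$ be the completed local ring and $\cO_\q$ the $p$-adic completion of $\widehat\fS_\q[1/E]$. The map $\phi$ extends to all these rings, and stays finite free with the same basis.

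\begin{proposition}\label{prop:glue}
Let $D$ be an \'etale $\phi$-module. Suppose that for each $\q$ there is a finite free $\widehat\fS_\q$-module $M_\q$, with a map $\Phi\colon\phi^*M_\q\to M_\q$ whose cokernel is killed by $E$, such that $M_\q\otimes\cO_\q\cong D\otimes\cO_\q$ compatibly with $\Phi$. Then $D\cong M\otimes_\fS\cO$ for a Breuil--Kisin module $M$.
\end{proposition}
\begin{proof}
\textbf{Step 1: the truncations.} Put
\[
M_n=\ker\Bigl(D/p^n\longrightarrow\bigoplus_\q\frac{(M_\q/p^n)[1/E]}{M_\q/p^n}\Bigr).
\]
Then $M_n[1/E]=D/p^n$. As $M_\q/p$ has no $E$-torsion, there are exact sequences
\begin{equation}\label{eq:Mn}
0\to M_{n-1}\xrightarrow{\ p\ }M_n\to M_1.
\end{equation}
Let $\bar\fS=k[[x_1,\dots,x_d]]$ and let $h\neq0$ be the image of $E$ in it. Embed $D/p$ in a free module $\bar\fS[1/h]^t$. The elements of $M_1$ have poles of bounded order at each prime divisor of $h$, so $M_1\subset h^{-c}\bar\fS^t$ for some $c$. Hence $M_1$ is finitely generated, and by \eqref{eq:Mn} so is every $M_n$.

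Since $\phi$ is finite free, $\phi^*M_n$ is obtained in the same way from $\phi^*D$ and the $\phi^*M_\q$. Therefore $\Phi$ and $\Psi=E\Phi^{-1}$ induce maps between $\phi^*M_n$ and $M_n$, compatible with the transition maps.

\textbf{Step 2: a uniform bound.} We claim that $h$ kills $C_n=\coker(M_n\to M_1)$ for every $n$. Let $I\subset\bar\fS$ be the annihilator of $C_n$. It is nonzero because $C_n[1/h]=0$. By flatness of Frobenius, the annihilator of $\phi^*C_n$ is the ideal $I^{[p]}$ generated by the $p$-th powers of elements of $I$. Multiplication by $h$ on $\phi^*C_n$ equals $\Psi\Phi$, so it factors through $C_n$. Hence
\[
hI\subset I^{[p]}.
\]
By induction $h^{1+p+\dots+p^{e-1}}I\subset I^{[p^e]}$, and so $h^{p^e}I\subset I^{[p^e]}$. Using flatness again,
\[
I\subset(I^{[p^e]}:h^{p^e})=(I:h)^{[p^e]}\qquad\text{for all }e.
\]
As $I\neq0$, Krull's intersection theorem forces $(I:h)=\bar\fS$. This proves the claim.

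\textbf{Step 3: the limit.} Let $M=\varprojlim M_n\subset D$. It is torsion-free. The functor $\varprojlim^1$ vanishes on systems of finite modules over a complete noetherian local ring \cite[Th\'eor\`eme 8.1]{Jen}. So \eqref{eq:Mn} identifies $M/p$ with $\bigcap_n\im(M_n\to M_1)$. By Step 2,
\[
hM_1\subset M/p\subset M_1.
\]
As $M$ is $p$-adically separated, it is finitely generated. The map $M\otimes\cO\to D$ is an isomorphism modulo $p$ and $D$ has no $p$-torsion, so it is an isomorphism. Finally $\phi^*M=\varprojlim\phi^*M_n$, so $M$ inherits $\Phi$ and $\Psi$.
\end{proof}

\section{Stable extension of $p$-divisible groups}\label{sec:pdiv}

In this section $R$ is a complete regular local ring with algebraically closed residue field $k$ of characteristic $p$. A regular system of parameters $x_1,\dots,x_d$ gives a presentation $R=\fS/E$ as in Section \ref{sec:BK}. We take $E=p$ if $pR=0$.

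\begin{definition}
Let $f\in R$ be nonzero. A $p$-divisible group $H$ over $R[1/f]$ is \emph{stably extendable} if there are a $p$-divisible group $G$ over $R$ and homomorphisms $\alpha\colon H\to G$ and $\beta\colon G\to H$ over $R[1/f]$ such that $\alpha$ is a closed immersion and $\beta\alpha$ is a power of $p$.
\end{definition}

\subsection{Dieudonn\'e theory}
Let $\Lambda$ be a $p$-adically complete regular ring. Ansch\"utz and Le Bras \cite{ALB} attach to a $p$-divisible group $G$ over $\Lambda$ a finite locally free crystal $\cM(G)$ on the prismatic site of $\Lambda$. The construction is contravariant and commutes with base change. The value of $\cM(G)$ on a prism $(\mathfrak A,I)$ carries a map $\Phi$ whose cokernel is killed by $I$. We need three results about it.
\begin{itemize}
\item[(D1)] The functor $G\mapsto\cM(G)(\fS)$ is an anti-equivalence between $p$-divisible groups over $R$ and free Breuil--Kisin modules (\cite[Theorem 4.74]{ALB} with \cite[Theorem 1.1.1]{Ito}).

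\item[(D2)] Suppose that $p\Lambda=0$ and that $\Lambda$ has a finite $p$-basis. Let $\mathfrak A$ be a $p$-adic lift of $\Lambda$ with a lift $\phi$ of Frobenius. Then $\phi^*\cM(G)(\mathfrak A)$, with $\phi^*\Phi$, is the value on $\mathfrak A$ of the crystalline Dieudonn\'e crystal with its Frobenius \cite[\S4.3]{ALB}. It therefore carries a connection, and the resulting functor to modules with Frobenius and connection is fully faithful \cite[1.3.3, 4.1.1]{BM}.

\item[(D3)] There is an equivalence $T\mapsto\DD(T)$, compatible with base change, from $\Z_p$-local systems on $\Spec\Lambda[1/p]$ to crystals of \'etale $\phi$-modules over the rings $\mathfrak A[1/I]^\wedge_p$ \cite[Corollary 3.8]{BS}. This also holds for perfectoid $\Lambda$, where such a crystal is the same as its value on the corresponding perfect prism. There is a natural isomorphism
\[
\cM(G)(\mathfrak A)\otimes\mathfrak A[1/I]^\wedge_p\cong\DD\bigl((T_pG)^\vee\bigr)(\mathfrak A).
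\]
It is obtained by applying $\cM$ to the homomorphisms $\Q_p/\Z_p\to G$ over perfectoid covers. Its bijectivity is checked over algebraically closed fields, where it is part of \cite[Theorem 14.4.1]{SW}; see also \cite[\S3]{DLMS}.
\end{itemize}

\subsection{Mixed characteristic}

\begin{lemma}\label{lem:ff}
Suppose that $K$ has characteristic zero and that no $x_i$ divides $p$ in $R$. Then the functor $T\mapsto\DD(T)(\fS)$, from $\Z_p$-local systems on $\Spec R[1/p]$ to \'etale $\phi$-modules, is fully faithful.
\end{lemma}
\begin{proof}
Let $R_n=W[[x_1^{1/p^n},\dots,x_d^{1/p^n}]]/E$. This is a regular local ring, finite over $R$. Let $R_\infty=\bigcup R_n$, with fraction field $K_\infty$. The $p$-adic completion $\widehat R_\infty$ is the perfectoid ring corresponding to the perfection of the prism $(\fS,E)$. Base change to the perfection is faithful on \'etale $\phi$-modules. By (D3), it turns a morphism $\DD(T)(\fS)\to\DD(T')(\fS)$ into a morphism $u\colon T\to T'$ over $\widehat R_\infty[1/p]$. We have to show that $u$ is $G_K$-equivariant.

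The ring $R_\infty$ is henselian along $p$. So $R_\infty[1/p]$ and $\widehat R_\infty[1/p]$ have the same finite \'etale covers \cite[5.4.53]{GR}, and $u$ is $G_{K_\infty}$-equivariant.

Let $N\subset G_K$ be the closed subgroup generated by the inertia groups above the primes $(x_i)$. These primes lie in $\Spec R[1/p]$, so $N$ acts trivially on $T$ and $T'$. An inertia group above $(x_i)$ permutes the $p^n$-th roots of $x_i$ transitively, and fixes those of $x_j$ for $j\neq i$. So $N$ acts transitively on the $K$-embeddings of $\Frac R_n$ in $K^s$, for each $n$. By compactness $G_K=N\cdot G_{K_\infty}$, and the lemma follows.
\end{proof}

\begin{theorem}\label{thm:mixed}
Suppose that $K$ has characteristic zero. Let $H$ be a $p$-divisible group over $K$ that extends over $R_\p$ for every prime $\p$ of height one. Then $H$ extends over $R[1/p]$, and this extension is stably extendable.
\end{theorem}
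\begin{proof}
By (F1), $T=T_pH$ is a local system on $\Spec R[1/p]$, which is the first assertion. The second is trivial if $d=1$, so let $d\geq2$. As $k$ is infinite and $p$ has finitely many prime divisors, we can choose the parameters so that no $x_i$ divides $p$.

Let $D=\DD(T^\vee)(\fS)$. A minimal prime $\q$ of $(p,E)$ corresponds to a prime divisor $\p$ of $p$ in $R$, and $(\widehat\fS_\q,E)$ is a prism over the completion of $R_\p$. Let $M_\q$ be the value on this prism of the crystal attached to the extension of $H$ over $R_\p$. By (D3), the hypotheses of Proposition \ref{prop:glue} hold. So $D=M\otimes\cO$ for a Breuil--Kisin module $M$.

Take $Q$, $i$ and $r$ as in Theorem \ref{thm:summand}, and write $Q=\cM(G)(\fS)$ using (D1). By (D3) and Lemma \ref{lem:ff}, the maps $i$ and $r$ come from morphisms of local systems $T^\vee\to(T_pG)^\vee\to T^\vee$. Their composite is a power of $p$. The second is surjective, as one sees at a geometric point, because $r$ is. The dual maps are the required $\alpha$ and $\beta$.
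\end{proof}

\subsection{Characteristic $p$}
When $E=p$, the estimate in Proposition \ref{prop:glue} gives no information. We use instead the purity theorem for $F$-isocrystals: on a smooth $k$-variety, a convergent $F$-isocrystal defined outside a closed subset of codimension at least $2$ extends to the whole variety \cite[Theorem 3.1]{Shi}. For the isocrystal of an abelian scheme, which is the only case needed later, this also follows from \cite[Th\'eor\`eme 7]{Ete} and \cite[5.3.3]{Ked}.

\begin{proposition}\label{prop:charp}
Let $S$ be a smooth connected affine $k$-scheme, and $H$ a $p$-divisible group over an open $U\subset S$ whose complement has codimension at least $2$. Let $f$ be a nonzero function on $S$ with $S[1/f]\subset U$, and let $R$ be the completed local ring of $S$ at a closed point. Then the pullback of $H$ to $R[1/f]$ is stably extendable.
\end{proposition}
\begin{proof}
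\textbf{Step 1: the module.} After shrinking $S$, choose \'etale coordinates $x_1,\dots,x_d$ centred at the given point. They determine a $p$-adic lift $\mathfrak A$ of $\cO(S)$, a lift of Frobenius with $\phi(x_i)=x_i^p$, and a flat $\phi$-equivariant map $\mathfrak A\to\fS$. Let $\fU\subset\Spf\mathfrak A$ be the open formal subscheme with underlying space $U$. Then $H^0(\fU,\cO_\fU)=\mathfrak A$.

The crystal $\cM(H)$ gives a vector bundle $\cN$ on $\fU$ with maps $\Phi$ and $\Psi$. By (D2), $\phi^*\cN$ has a connection, and $\phi^*\cN[1/p]\cong\cN[1/p]$ underlies the $F$-isocrystal of $H$. By purity it comes from a finite projective $\mathfrak A[1/p]$-module. So there is a submodule $L$ of some $\mathfrak A^t$ with
\[
p^aL|_\fU\subset\cN\subset L|_\fU.
\]
The coherent subsheaf $\cN/p^aL$ of $L/p^aL$ extends from $U$ to $S$. Replacing $L$ by the preimage of an extension, we may assume that $L|_\fU=\cN$.

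The module $N=H^0(\fU,\cN)$ lies between $L$ and $\mathfrak A^t$. So it is finitely generated, and $N|_\fU=\cN$. As $\phi$ is finite free, $\phi^*N=H^0(\fU,\phi^*\cN)$. Hence $M=N\otimes_{\mathfrak A}\fS$ is a Breuil--Kisin module, and $\phi^*M$ has a connection for which $\phi^*\Phi$ is horizontal. Over the $p$-adic completion of $\fS[1/f]$, it becomes the crystalline Dieudonn\'e module of $H$.

\textbf{Step 2: horizontality.} Take $Q=\cM(G)(\fS)$, $i$ and $r$ as in Theorem \ref{thm:summand} and (D1). We claim that $\phi^*i$ and $\phi^*r$ are horizontal. Let $u\colon D_1\to D_2$ be either of them, and write $F_j$ and $V_j$ for the Frobenius and Verschiebung of $D_j$. The map
\[
\epsilon=\nabla u-(u\otimes1)\nabla\colon D_1\to\bigoplus_{m=1}^dD_2\,dx_m
\]
is linear. We have $d\phi=p\theta$, where $\theta(dx_m)=x_m^{p-1}dx_m$. Differentiating $uF_1=F_2\circ\phi^*u$ gives $\epsilon F_1=p(F_2\otimes\theta)\circ\phi^*\epsilon$. Composing with $V_1$ and dividing by $p$, we obtain
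\[
\epsilon=(F_2\otimes\theta)\circ\phi^*\epsilon\circ V_1.
\]
So if $\epsilon$ vanishes modulo $J^n$, it vanishes modulo $J^{pn+p-1}$. Starting from $n=0$, we find $\epsilon=0$.

The ring $R[1/f]$ is regular with $p$-basis $x_1,\dots,x_d$. By (D2), the maps $\phi^*r$ and $\phi^*i$ come from homomorphisms $\alpha\colon H\to G$ and $\beta\colon G\to H$ over $R[1/f]$, and $\beta\alpha$ is a power of $p$. As $r$ is surjective, $\alpha$ is a closed immersion on every geometric fibre, hence a closed immersion.
\end{proof}

\section{The criterion for good reduction}\label{sec:good}

\subsection{From $p$-divisible groups to abelian schemes}
We use two facts about an algebraically closed field $k$ of characteristic $p$. Every symmetric Newton polygon is that of an abelian variety over $k$ \cite{TateB}. Two quasi-polarized $p$-divisible groups over $k$ with the same Newton polygon are related by a quasi-isogeny respecting the quasi-polarizations \cite[\S3]{Oort}. Hence every quasi-polarized $p$-divisible group over $k$ is quasi-isogenous to that of a polarized abelian variety.

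\begin{proposition}\label{prop:ST}
Let $R$ be a complete regular local ring with algebraically closed residue field $k$ of characteristic $p$. Let $A$ be an abelian scheme over $R[1/f]$ with trivial monodromy, such that $H=A[p^\infty]$ is stably extendable. Then there are an abelian scheme $B$ over $R$ and a closed immersion of group schemes $A\to B$ over $R[1/f]$.
\end{proposition}
\begin{proof}
We may assume that $\dim R\geq1$. Let $G$, $\alpha$, $\beta$ be as in the definition, with $\beta\alpha=p^a$. Choose a polarization $\lambda$ of $A$. We use the same letter for the induced antisymmetric map $H\to H^\vee$.

\textbf{Step 1: a quasi-polarization.} Let $G^+=G\times G^\vee$. It has the principal quasi-polarization $\mu(g,g')=(g',-g)$. The map $\alpha^+=(\alpha,\beta^\vee\lambda)\colon H\to G^+$ is a closed immersion, and
\begin{equation}\label{eq:pol}
(\alpha^+)^\vee\mu\,\alpha^+=\alpha^\vee\beta^\vee\lambda-\lambda^\vee\beta\alpha=2p^a\lambda.
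\end{equation}

\textbf{Step 2: a special fibre for $A$.} Blow up $\m$, and let $V$ be the completed local ring at the generic point of the exceptional divisor. It is a discrete valuation ring dominating $R$, whose residue field $\kappa$ is finitely generated over $k$. By \cite{ST}, $A$ extends to an abelian scheme $A_V$ over $V$, and all points of $l$-power order of $A_\kappa$ are $\kappa$-rational.

Let $\rho\colon A_0\otimes_k\kappa\to A_\kappa$ be the $\kappa/k$-trace. Its kernel is finite, and $A_\kappa(\kappa)/\rho(A_0(k))$ is finitely generated by the Lang--N\'eron theorem. So the image of $\rho$ contains the divisible group $A_\kappa[l^\infty](\kappa)$, and $\rho$ is an isogeny. The polarization $2p^a\rho^*\lambda$ comes from a polarization $\lambda_0$ of $A_0$.

By the theorems of Tate \cite{Tate} and de Jong \cite{dJ}, $\alpha^+$ extends to a homomorphism $A_V[p^\infty]\to G^+_V$. Homomorphisms between $p$-divisible groups over $k$ do not change under field extension, so $\alpha^+_\kappa\circ\rho$ comes from a homomorphism
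\[
\alpha_0\colon A_0[p^\infty]\to G^+_k.
\]
By \eqref{eq:pol}, it pulls $\mu$ back to $\lambda_0$.

\textbf{Step 3: constructing $B$.} Up to isogeny, $G_k^+$ is therefore the orthogonal sum of $A_0[p^\infty]$ and another quasi-polarized $p$-divisible group. So there are a polarized abelian variety $(C_0,\lambda_C)$ over $k$ and a quasi-isogeny
\[
\gamma\colon(A_0\times C_0)[p^\infty]\to G_k^+
\]
that extends $\alpha_0$ and pulls $\mu$ back to $\lambda_0\times\lambda_C$. Choose $m$ such that $p^m\gamma$ is an isogeny, and put $B_0=(A_0\times C_0)/\ker(p^m\gamma)$. Then $B_0[p^\infty]=G_k^+$, and $p^c\mu$ is induced by a polarization of $B_0$ for some $c$.

By the Serre--Tate theorem \cite{Katz}, the pair $(G^+,p^c\mu)$ defines a polarized formal lift of $B_0$ over $R$. By Grothendieck's existence theorem, it comes from an abelian scheme $B$ over $R$ with $B[p^\infty]=G^+$.

\textbf{Step 4: the homomorphism.} Compose a multiple of $\rho^{-1}$ with the map $A_0\to B_0$. This gives a homomorphism $A_\kappa\to B_\kappa$ that induces $n\alpha^+_\kappa$ on $p$-divisible groups, for some integer $n\geq1$. Since $n\alpha^+_\kappa$ lifts to $V$, the same two theorems lift it to $u\colon A_V\to B_V$. By Lemma \ref{lem:hom}, $u$ is defined over $K$. By (F2), it is defined over $R[1/f]$. It induces $n\alpha^+$, so it is divisible by the largest power of $p$ dividing $n$. After dividing, we may assume that $u$ is injective on $A[p^\infty]$. Its kernel is then finite of order prime to $p$.

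For each prime $l'$ dividing this order, choose an open subgroup of $T_{l'}B$ whose intersection with $u(V_{l'}A)$ is $u(T_{l'}A)$. The prime-to-$p$ torsion of $B$ is constant over $R$, so these subgroups define an \'etale isogeny $B'\to B$ of abelian schemes over $R$. The map $u$ lifts to a homomorphism $A\to B'$ with trivial kernel, which is a closed immersion.
\end{proof}

\subsection{Proof of the criterion}
From now on $R$ is again an arbitrary strictly henselian regular local ring.

\begin{theorem}\label{thm:good}
For an abelian variety $A$ over $K$, the following are equivalent:
\begin{itemize}
\item[a)] $A$ has trivial monodromy;
\item[b)] $A$ has good reduction at every prime of height one of $R$;
\item[c)] $A$ is an abelian subvariety of $B_K$ for some abelian scheme $B$ over $R$;
\item[d)] $A$ is an isogeny factor of the jacobian of $C_K$ for some smooth proper curve $C$ over $R$.
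\end{itemize}
\end{theorem}
\begin{proof}
The equivalence of a) and b) follows from (F1) and \cite{ST}. Clearly d) implies a).

Assume c), with $B\neq0$. The scheme $B$ is projective by (F2), and $k$ is infinite. By Bertini's theorem, $B$ contains a smooth relative curve $C$ that is a complete intersection of ample divisors. Such a curve generates $B_K$, so the jacobian of $C_K$ maps onto $B_K$. This gives d).

It remains to prove that a) implies c). Spread $A$ out over some $R[1/f]$ and apply Lemma \ref{lem:limit}. We can write $R_1=\cO^{sh}_{S,s}$, where $S$ is a connected regular affine scheme of finite type over $\Z[1/l]$ and $A$ is defined over $S[1/f]$. After shrinking $S$, every component of the divisor of $f$ passes through $s$. Then $A$ has good reduction at the generic point of each component. So it extends over an open $U\subset S$ whose complement has codimension at least $2$.

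Choose a closed point $s_0$ in the closure of $s$. Its residue field is finite, of characteristic $p$ say. Let $R_0=\cO^{sh}_{S,s_0}$. Its completion $\widehat R_0$ has algebraically closed residue field, and $A$ has good reduction at all primes of height one of $\widehat R_0$. In particular, the monodromy of $A$ over $\widehat R_0$ is trivial.

If $K$ has characteristic zero, so does $\Frac\widehat R_0$. We then replace $f$ by $pf$, which is still nonzero in $K$, and apply Theorem \ref{thm:mixed}. Otherwise $S$ is smooth over $\F_p$, and we apply Proposition \ref{prop:charp}. In both cases $A[p^\infty]$ is stably extendable over $\widehat R_0[1/f]$.

Proposition \ref{prop:ST} gives an abelian scheme $B$ over $\widehat R_0$ and a closed immersion $A\to B$ over $\widehat R_0[1/f]$. By (F4), such data exist over $R_0$. There is a homomorphism $R_0\to R_1$ over $S$, and pulling back along $R_0\to R_1\to R$ proves c).
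\end{proof}

\begin{corollary}\label{cor:neron}
If $A$ has trivial monodromy, it is the generic fibre of a proper $R$-group scheme $N$ such that $N(T)=A(T_K)$ for every smooth $R$-scheme $T$.
\end{corollary}
\begin{proof}
Embed $A$ in $B_K$ and $B_K/A$ in $B'_K$, for abelian schemes $B$ and $B'$ over $R$. By (F2) we get a homomorphism $B\to B'$; let $N$ be its kernel. Both $B$ and $B'$ have the mapping property by (F3), hence so does $N$.
\end{proof}

\section{The criterion for semiabelian reduction}\label{sec:semi}

\subsection{Degeneration data}
We recall what we need from \cite[Chapters II and III, especially III.7]{FC}. Let $\Lambda$ be an excellent normal domain, complete with respect to a radical ideal $I$. By a \emph{degeneration datum} we mean a tuple $(C,\lambda,Y,c,\tau)$, where:
\begin{itemize}
\item $(C,\lambda)$ is a polarized abelian scheme over $\Lambda$, with Poincar\'e biextension $\mathcal P_C$;
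\item $Y$ is a free abelian group of finite rank and $c\colon Y\to C(\Lambda)$ is a homomorphism;
\item $\tau$ is a symmetric trivialization, over $\Frac\Lambda$, of the biextension $(c\times\lambda c)^*\mathcal P_C^{-1}$ of $Y\times Y$.
\end{itemize}
We require the following \emph{positivity}: for $y\neq0$, the rational section $\tau(y,y)$ is regular on $\Spec\Lambda$ and vanishes modulo $I$.

Mumford's construction attaches to such a datum a semiabelian scheme over $\Lambda$ whose generic fibre is a polarized abelian variety. Its formal completion along $I$ is an extension of that of $C$ by the torus with character group $Y$. The construction is an equivalence between data with $\lambda$ principal and semiabelian schemes that have principally polarized generic fibre and are, modulo $I$, an extension of an abelian scheme by a split torus. It commutes with continuous injective base change.

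A datum also defines a $1$-motive over $\Frac\Lambda$. A morphism of these $1$-motives induces a homomorphism of the abelian varieties. The $l$-adic Tate module of the abelian variety is functorially that of the $1$-motive, with graded pieces $Y^\vee\otimes\Z_l(1)$, $T_lC$ and $Y\otimes\Z_l$.

\subsection{The complete case}

\begin{proposition}\label{prop:semi}
Suppose that $R$ is complete, and let $A$ be an abelian variety over $K$ with unipotent monodromy. Then there is an abelian variety $A''$ with trivial monodromy such that $A\times A''$ is isogenous to the generic fibre of a semiabelian scheme over $R$, provided that $A$ is principally polarized.
\end{proposition}
\begin{proof}
We may assume that $\dim R\geq1$. The plan is to construct a degeneration datum for $A$ on an alteration of $\Spec R$, and then to enlarge its abelian part so that it is defined over $R$.

\textbf{Step 1: the alteration.} Let $K'=K(A[l^2])$ and $\Gamma=\Gal(K'|K)$. The moduli scheme of principally polarized abelian varieties with level $l^2$ has a projective compactification over which the universal family extends to a semiabelian scheme \cite[IV.6.7, V.5.8]{FC}. The $\Gamma$-conjugates of the moduli point of $A_{K'}$ define a $K'$-point of a product of copies of this compactification. Take its closure in the product with the blow-up of $\Spec R$ at $\m$, and normalize in $K'$.

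We get a normal projective $R$-scheme $X$ with function field $K'$, and a semiabelian scheme $\cG$ over $X$ extending $A_{K'}$. The group $\Gamma$ acts on $X$, and on $\cG$ by (F2). The reduced closed fibre $X_0$ has pure codimension one. It is connected, because $H^0(X,\cO_X)$ is a domain finite over $R$ and hence local.

\textbf{Step 2: the toric rank of $\cG$ is constant on $X_0$.} Let $Z$ be an irreducible component of $X_0$, with generic point $\eta$. Let $C_\eta$ be the abelian part of $\cG_\eta$. There is an injection $V_l\cG_\eta\to V_lA$, equivariant for a decomposition group at $\eta$. So the Galois group of $k(\eta)$ acts unipotently on $V_lC_\eta$. As $k(\eta)$ is finitely generated over a separably closed field, this action is also semisimple \cite[3.4.13]{DelW}. Hence it is trivial.

Let $z\in Z$ be another point, and pull $\cG$ back to a discrete valuation ring of $k(\eta)$ centred at $z$. The maximal torus of $\cG_\eta$ extends to a subtorus \cite[I.2.9]{FC}. The quotient is a semiabelian scheme with generic fibre $C_\eta$. Since $C_\eta$ has good reduction by \cite{ST}, the quotient is abelian by (F2). So the toric ranks at $z$ and $\eta$ agree, and we conclude because $X_0$ is connected.

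\textbf{Step 3: the fixed and toric parts.} By Step 2, $\cG|_{X_0}$ is an extension of an abelian scheme by a torus $T_0$ \cite[I.2.11]{FC}. The finite \'etale groups $T_0[l^n]\subset\cG[l^n]|_{X_0}$ lift uniquely to finite \'etale subgroups of $\cG[l^n]$ over $X$, since $X$ is proper over $R$. These subgroups are $\Gamma$-stable. They give $G_K$-stable subspaces
\[
V^t\subset V^f\subset V_lA
\]
whose restrictions to $G_{K'}$ are local systems on $X$.

Let $\p$ be a prime of height one of $R$. Every valuation of $K'$ above $\p$ has a centre on $X$. So inertia at $\p$ acts on $V^f$ through a finite group, and by unipotence it acts trivially. By (F1), $G_K$ acts trivially on $V^f$. In particular $T_0[l^n]$ is constant for all $n$, so $T_0$ is split. Let $Y$ be its character group. Then $\Gamma$ acts trivially on $Y$, because $G_K$ acts trivially on $V^t$.

\textbf{Step 4: a datum over $K$.} Cover the formal completion of $X$ along $X_0$ by connected affine opens $\Spf\Lambda$. Each $\Lambda$ is an excellent normal domain, and $\cG_\Lambda$ has a degeneration datum. By functoriality, the abelian parts, their polarizations and the maps $c$ glue. By Grothendieck's existence theorem, they come from a principally polarized abelian scheme $(C,\lambda)$ over $X$ and a homomorphism $c\colon Y\to C(X)$.

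The sections $\tau(y,y)$ are regular, so they also glue and algebraize. For $y,y'\in Y$ we have
\[
\bigl(\tau(y,y')\,\tau(y,y)\,\tau(y',y')\bigr)^2=\tau(y+y',y+y')\,\tau(y,y)\,\tau(y',y').
\]
As each $\Lambda$ is normal, the product in brackets is regular, and it algebraizes as well. So $\tau$ is defined over $K'$.

The construction is canonical, so $\Gamma$ acts on $(C,\lambda,Y,c,\tau)$. By Galois descent, the generic fibre of this tuple comes from a tuple $(C_K,\lambda,Y,c,\tau)$ over $K$. We have $V_lC_K=V^f/V^t$, so $C_K$ has trivial monodromy.

\textbf{Step 5: a datum over $R$.} By Theorem \ref{thm:good} there are an abelian scheme $B$ over $R$ and an embedding $\iota\colon C_K\to B_K$. By Poincar\'e reducibility over $K$ and (F2), $B$ has a polarization $\lambda_B$ with $\iota^\vee\lambda_B\iota=n\lambda$ for some $n\geq1$. By (F3), the map $c'=\iota c$ takes values in $B(R)$. By (F2), $\iota$ extends to $C\to B_X$. So on $X$ we have
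\[
(c'\times\lambda_Bc')^*\mathcal P_B^{-1}=\bigl((c\times\lambda c)^*\mathcal P_C^{-1}\bigr)^{\otimes n}.
\]
Put $\tau'=\tau^{\otimes n}$. For $y\neq0$, $\tau'(y,y)$ is a rational section of a line bundle on $\Spec R$. Its pullback to $X$ is regular and vanishes on $X_0$. As $R$ is normal and $X$ is proper and surjective over $R$, the section $\tau'(y,y)$ is regular and vanishes modulo $\m$.

Thus $(B,\lambda_B,Y,c',\tau')$ is a degeneration datum over $R$. Let $\cG'$ be the associated semiabelian scheme and $A'$ its generic fibre.

\textbf{Step 6: comparing $A$ and $A'$.} Let $V$ be the completed local ring of $X$ at a generic point of $X_0$. Over $V$ both data are available. There is a morphism from the first $1$-motive to the second, given by the identity on the period group $Y$, by $\iota$ on abelian parts, and by multiplication by $n$ on character groups. It is injective on each graded piece of the Tate module. So it induces a homomorphism $A\to A'$ with finite kernel over $\Frac V$.

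The variety $A'$ has unipotent monodromy by Lemma \ref{lem:unip} below. By Lemma \ref{lem:hom}, the homomorphism is defined over $K$. So $A'$ is isogenous to $A\times A''$ for some $A''$.

Let $t$ be the rank of $Y$. The $G_K$-invariants have codimension at most $t$ in $V_lA'$, since the closed fibre of $\cG'$ has toric rank $t$. They have codimension at least $t$ in $V_lA$, since the reduction of $A$ over $V$ has toric rank $t$. So $G_K$ acts trivially on $V_lA''$.
\end{proof}

\begin{lemma}\label{lem:unip}
An abelian variety $A'/K$ that extends to a semiabelian scheme $\cG'$ over $R$ has unipotent monodromy.
\end{lemma}
\begin{proof}
This is the argument of \cite[IX]{SGA7}; see also \cite[\S1]{Ore}. As $R$ is strictly henselian, $V_l\cG'_k$ lifts to a subspace $V^f\subset V_lA'$ on which $G_K$ acts trivially. Fix a polarization. The orthogonality theorem \cite[IX, 2.4]{SGA7}, over a discrete valuation ring of $K$ dominating $R$, shows that $(V^f)^\perp\subset V^f$. The quotient $V_lA'/V^f$ is dual to $(V^f)^\perp$, so $G_K$ acts trivially on it.
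\end{proof}

\subsection{Proof of the criterion}

\begin{theorem}\label{thm:semi}
Let $R$ be a strictly henselian regular local ring, $f\in R$ nonzero, and $A$ an abelian scheme over $R[1/f]$. The following are equivalent:
\begin{itemize}
\item[a)] $A$ has unipotent monodromy;
\item[b)] there is a semiabelian scheme over $R$ whose restriction to $R[1/f]$ is abelian and has $A$ as an isogeny factor.
\end{itemize}
\end{theorem}
\begin{proof}
Lemma \ref{lem:unip} shows that b) implies a). Assume a). Property b) is stable under pullback and concerns data of finite presentation. By Lemma \ref{lem:limit} and (F4), we may therefore assume that $R$ is complete. By Zarhin's trick, we may replace $A$ by $(A\times A^\vee)^4$ and assume that it is principally polarized.

Proposition \ref{prop:semi} gives a semiabelian scheme $\cG'$ over $R$ with $\cG'_K$ isogenous to $A_K\times A''$, where $A''$ has trivial monodromy. So $V_l\cG'_K$ is a local system on $\Spec R[1/f]$. Applying \cite{ST} to discrete valuation rings of $K$ centred at the points of $\Spec R[1/f]$, we see that $\cG'$ is abelian there. The homomorphisms $A_K\to\cG'_K\to A_K$ extend over $R[1/f]$ by (F2).
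\end{proof}

Every abelian variety over $K$ spreads out over some $R[1/f]$, so this theorem and Lemma \ref{lem:unip} prove Theorem \ref{intro:semi}.

\begin{corollary}\label{cor:nc}
Let $S$ be a regular scheme, $D$ a normal crossing divisor on $S$, and $A$ an abelian scheme over $U=S\setminus D$ with semiabelian reduction at the generic points of $D$. Then every point of $S$ has an \'etale neighbourhood $S'$ carrying a semiabelian scheme whose restriction to $U\times_SS'$ is abelian and has the pullback of $A$ as an isogeny factor.
\end{corollary}
\begin{proof}
Let $R$ be a strict henselization of $S$, and $f\in R$ an equation of $D$. The inertia groups at the components of $D$ act unipotently on $V_lA$, hence tamely. By Abhyankar's lemma \cite[XIII, 5.2]{SGA1}, the tame fundamental group of $R[1/f]$ is commutative and generated by these inertia groups. So $A$ has unipotent monodromy. Apply Theorem \ref{thm:semi} and spread out.
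\end{proof}

\section{Two examples}\label{sec:ex}

In this section $k=\overline\F_p$ and $W=W(k)$.

\subsection{The complementary factor is needed}

\begin{example}\label{ex:factor}
Let $p\equiv\pm2\pmod5$ be an odd prime. We construct an abelian surface with trivial monodromy that is not isogenous to the generic fibre of any abelian scheme over $R$. The ring is
\[
R=W[[x,y]]/(p-x^N)=\cO_L[[y]],
\]
where $N$ is a large power of $p$ and $\cO_L=W[p^{1/N}]$.

Let $A_1$ be the jacobian over $W$ of the curve $v^2=u^5-1$. It has complex multiplication by $\Z[\zeta_5]$, in which $p$ is inert, so its reduction is supersingular. The Galois group of $W[1/p]$ acts on $A_1[p]\cong\F_{p^4}$ by the product of the two fundamental characters of level $4$ given by the CM type \cite[\S3.4]{Ray}. These two characters are not complex conjugate, so one is the $p$-th power of the other. The image is therefore the subgroup of $\F_{p^4}^\times$ of order $(p-1)(p^2+1)$. It is not contained in $\F_{p^2}$, so $A_1[p]$ is irreducible. It stays irreducible over $L$, whose degree is a power of $p$.

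Let $\mathcal A_2$ be the smooth $W$-scheme of principally polarized abelian surfaces with level $4$. There is a nonconstant map $g\colon\PP^1_k\to\mathcal A_2$ sending $(1:0)$ to the supersingular point $A_{1,k}$ \cite{MB,KO}. Choose $N$ such that
\[
H^1\bigl(\PP^1_k,\ g^*T_{\mathcal A_2/W}(j-1)\bigr)=0\qquad\text{for all }j\geq N.
\]
Let $X\subset\PP^1_R$ be the blow-up of $\m$, with exceptional curve $F$. Let $Z\cong\Spec\cO_L$ be the strict transform of $y=0$.

Since $p\in\m^N$, the divisor $NF$ is a $k$-scheme. It projects to $\PP^1_k$, and so maps to $\mathcal A_2$ by $g$. On $NF\cap Z=\Spec\cO_L/p$ this map agrees with the one defined by $A_1$. We obtain a map $NF+Z\to\mathcal A_2$.

The ideal of $jF+Z$ in $(j+1)F+Z$ is $\cO_F(j-1)$. By the choice of $N$, the map extends successively to all the divisors $jF+Z$. Grothendieck's existence theorem gives an abelian scheme over $X$ that is nonconstant on $F$ and restricts to $A_1\otimes\cO_L$ on $Z$. Let $A$ be its generic fibre. Then $A$ has good reduction in codimension one, and $A[p]$ is irreducible because its restriction to $\Spec L$ is.

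Suppose that $A$ is isogenous to $B_K$ for an abelian scheme $B$ over $R$. By irreducibility, the only finite subgroups of $A$ of $p$-power order are the $A[p^n]$. So there is an isogeny $B_K\to A$ of degree prime to $p$. Its kernel extends to a constant subgroup of $B$, and therefore $A$ extends over $R$. By (F2), the family over $X$ is then constant on $F$, a contradiction.
\end{example}

\subsection{Regularity is needed}

\begin{example}\label{ex:normal}
We construct a strictly henselian \emph{normal} local domain $R$ of dimension two, and an abelian surface over $\Frac R$ with trivial monodromy that is not an isogeny factor of the generic fibre of any abelian scheme over $R$.

Let $X/W$ be a connected Shimura curve for an indefinite quaternion algebra over $\Q$ ramified at $p$, with maximal level at $p$ and deep level away from $p$. It carries a universal abelian surface $A$. By the theorem of \v Cerednik and Drinfeld \cite{BC}, $X$ is regular and its special fibre is a reduced normal crossing union of projective lines. The dual graph is a quotient of the Bruhat--Tits tree, and we take the level so deep that it has no cycle of length less than $8$.

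Fix a component $F_0$, and contract all components at distance at most $2$ from it \cite[6.7/4]{BLR}. Let $R$ be the henselization of the resulting normal surface at the image point. The exceptional fibre is a tree of projective lines, hence simply connected. By proper base change, $A$ has trivial monodromy over $\Frac R$.

A $W$-point of $X$ through $F_0$ gives a retraction $\sigma\colon R\to W$. We claim that every nonzero $g\in\ker\sigma$ vanishes to order at least $3$ along $F_0$. Let $a_v\geq0$ be the order of $g$ along the component $F_v$. Intersecting the divisor of $g$ with a contracted component $F_v$ gives
\[
\sum_{w\text{ adjacent to }v}(a_w-a_v)\leq0.
\]
For $v=0$ the inequality is strict, because $g$ vanishes on the chosen $W$-point. So there is a path starting at $F_0$ along which $a_v$ decreases strictly three times. This proves the claim.

Let $\kappa$ be the perfect closure of the function field of $F_0$, and embed the local ring of $X$ at $F_0$ in $V=W(\kappa)$. By the claim, the map $R\to V$ is congruent modulo $p^3$ to $R\xrightarrow{\sigma}W\to V$.

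Let $B$ be any abelian scheme over $R$. Then $B_V[p]$ and $(\sigma^*B)_V[p]$ are isomorphic modulo $p^3$. By \cite[Proposition 1.7]{Fon}, the number of points of the $p$-torsion of an abelian scheme over $V$, in any given finite extension of $V$, depends only on its reduction modulo $p^3$. Hence there is a finite extension $L_0$ of $W[1/p]$ such that $B[p]$ is constant over $L=L_0\cdot\Frac V$. So $G_L$ acts on $V_pB$ through a pro-$p$ group.

This is false for $V_pA$, whatever $L_0$ is. Indeed, the field generated by $A[p]$ contains that of the first Drinfeld covering. Over $F_0$, the geometric components of this covering reduce to the cover $z^{p+1}=t-t^p$ of the $t$-line \cite{Tei}. So the image of $G_L$ in $\Aut(A[p])$ has order divisible by $p+1$. Therefore $A$ is not an isogeny factor of the generic fibre of $B$.
\end{example}

\end{document}
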